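# Hitting times and sharp thresholds for factors of arbitrary graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly the graphs $F$ for which the random graph process, with high probability, contains an $F$-factor as soon as every vertex lies in a copy of $F$. They are the vertex-balanced graphs, a class that includes all strictly 1-balanced graphs. For these we give the sharp threshold explicitly, and we show that every other $F$ also has a sharp factor threshold. In particular, we prove the threshold conjecture of Johansson, Kahn and Vu in full. All results hold for uniform hypergraphs. The main new tool is a construction of linear-size absorbers at a density with no logarithmic factor.

## 1. Introduction

Fix $k\ge2$. Throughout, *graph* means $k$-uniform hypergraph; the reader may take $k=2$. Let $F$ be a fixed graph with $r$ vertices and at least one edge. An *$F$-factor* is a collection of vertex-disjoint copies of $F$ covering all vertices. We let $n\to\infty$ through multiples of $r$, and *whp* means with probability tending to one.

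Give the $k$-subsets of $[n]$ independent uniform labels in $[0,1]$, and let $G_p$ consist of those with label at most $p$. Then $G_p\sim G(n,p)$, and $(G_p)$ is the random graph process. Let $\tau_{\rm fac}$ be the first time that $G_p$ has an $F$-factor, and $\tau_{\rm cov}$ the first time that every vertex lies in a copy of $F$. Clearly $\tau_{\rm cov}\le\tau_{\rm fac}$. A sequence $p^*$ is a *sharp threshold* for $F$-factors if $\tau_{\rm fac}/p^*\to1$ in probability.

For a graph $J$ with at least two vertices put $d_1(J)=e(J)/(v(J)-1)$, and let
$$m=\max_{J\subseteq F}d_1(J).$$
The graph $F$ is *strictly 1-balanced* if only $F$ itself attains this maximum. It is *vertex-balanced* if each vertex $z$ lies in a subgraph attaining it. In that case let $s_z$ be the least number of edges of such a subgraph, and let $s=\max_z s_z$.

### Previous results

**Order of the threshold.** Johansson, Kahn and Vu [12, Conjecture 1.1] conjectured that the threshold has order $n^{-1/m}(\log n)^{1/s}$ if $F$ is vertex-balanced, and $n^{-1/m}$ otherwise. They also suggested a hitting-time version. They proved the conjecture for strictly 1-balanced $F$. Gerke and McDowell [7] proved it for graphs that are not vertex-balanced, and their method also covers some vertex-balanced graphs (see [2]). In general a polylogarithmic gap remained (see [6, 18]).

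**Sharp thresholds.** Kahn [14] found the sharp threshold when $F$ is a single hyperedge. By coupling with that result, Riordan [18] and Heckel [9] treated cliques, and Riordan treated the *nice* graphs, a class of 3-connected strictly 1-balanced graphs. Burghart, Heckel, Kaufmann, Müller and Pasch [3] extended this to all strictly 1-balanced $F$.

**Hitting times.** The statement that whp $\tau_{\rm fac}=\tau_{\rm cov}$ was known for an edge (Bollobás and Thomason [1]), trees (Łuczak and Ruciński [15]), a hyperedge (Kahn [13]), cliques (Heckel, Kaufmann, Müller and Pasch [10]) and nice graphs (Burghart, Kaufmann, Müller and Pasch [4]). These results do not cover, for example, any cycle of length at least four.

### New results

Let $F$ be vertex-balanced. An *atom at* $z\in V(F)$ is an inclusion-minimal subgraph $T$ containing $z$ with $d_1(T)=m$. Its *type* is its isomorphism class as a graph rooted at $z$, and $\operatorname{aut}_\bullet(T)$ is the number of its automorphisms fixing the root. Let $\mathcal T_z$ be the set of types of atoms at $z$. Define
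$$\kappa=\min_{\mathcal S}\sum_{T\in\mathcal S}\frac1{\operatorname{aut}_\bullet(T)},$$
where $\mathcal S$ ranges over the sets of types with exactly $s$ edges that meet $\mathcal T_z$ for every $z$ with $s_z=s$.

**Theorem 1.** *If $F$ is vertex-balanced, then whp $\tau_{\rm fac}=\tau_{\rm cov}$. Moreover,*
$$p^*=\left(\frac{\log n}{\kappa}\right)^{1/s}n^{-1/m}$$
*is a sharp threshold for $F$-factors.*

**Theorem 2.** *If $F$ is not vertex-balanced, then $F$-factors have a sharp threshold of order $n^{-1/m}$. Moreover, there is $c>0$ such that whp $\tau_{\rm cov}\le n^{-1/m-c}$.*

For strictly 1-balanced $F$ we have $s=e(F)$ and $\kappa=r/\operatorname{aut}(F)$. Theorem 1 therefore strengthens the main theorem of [3] to a hitting-time result. By Theorem 2, it does so for the largest possible class of graphs. Together the theorems prove the conjecture of [12] for every $F$. In Theorem 2 we do not identify a leading constant or prove that one exists.

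For example, the 5-cycle with a chord is vertex-balanced but not strictly 1-balanced. Its sharp threshold is $n^{-2/3}(\log n)^{1/6}$.

An *$F$-absorber of capacity $t$* in $G$ is a pair $(A,W)$ of disjoint vertex sets, with $|W|=2t$, such that $G[A\cup W']$ has an $F$-factor for every $t$-subset $W'\subseteq W$.

**Theorem 3.** *For every $F$ and $\varepsilon>0$ there is $C$ such that, if $p\ge Cn^{-1/m}$, then whp every set $U$ of at least $\varepsilon n$ vertices of $G(n,p)$ contains an $F$-absorber of capacity $\lfloor |U|/(24r)\rfloor$.*

We prove Theorem 3 in Section 3 by following the growth of a family of matchable vertex sets. The argument is in the spirit of Erdős and Rényi's work on random subset sums [5]. It uses robustly matchable bipartite graphs, an idea of Montgomery [16], and the fragment argument of Park and Pham [17]. We do not use the theorems of [12, 13, 14] or the couplings of [3, 9, 18].

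## 2. Preliminaries

### Tight subgraphs

For any graph $J$ put $f(J)=v(J)-e(J)/m$. Write $\lambda=pn^{1/m}$. The expected number of copies of a fixed $J$ in $G(n,p)$ containing $j$ given vertices is
$$O\big(n^{f(J)-j}\lambda^{e(J)}\big).\tag{1}$$

Every $J\subseteq F$ with at least one vertex has $f(J)\ge1$. Call $J$ *tight* if $f(J)=1$; single vertices are tight. Fix $\sigma\in(0,1]$ such that $f(J)\ge1+\sigma$ for all other such $J$. For all graphs $J,J'$,
$$f(J\cup J')+f(J\cap J')=f(J)+f(J').\tag{2}$$
Hence, if $J$ is a copy of a subgraph of $F$ and $J'$ is any graph sharing a vertex with it, then
$$f(J\cup J')\le f(J')+f(J)-1.\tag{3}$$

Tight subgraphs are induced, since adding an edge decreases $f$. By (2), if two tight subgraphs share a vertex, their union and intersection are tight. This has two consequences.

* The maximal tight subgraphs, which we call *clusters*, partition $V(F)$. Let $\widehat F\subseteq F$ be their union. Every cluster has an edge if and only if $F$ is vertex-balanced.
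* Distinct atoms at $z$ share only $z$. Their union is tight and lies in the cluster of $z$.

A *tile* is a copy of a cluster.

### Quoted tools

We use the inequalities of Chernoff and Harris, the bounded differences inequality (see [11]), and the following three results.

**Janson's inequalities** [11, Section 2.2]. Consider a finite indexed family of nonempty edge sets. Let $\mu$ be the expected number present in $G(n,p)$. Let $\Delta$ be the expected number of ordered pairs of distinct indices whose sets intersect and are both present. Then the probability that none is present is at most
$$\min\left\{\exp(-\mu+\Delta),\ \exp\left(-\frac{\mu^2}{2(\mu+\Delta)}\right)\right\}.$$

**Haxell's theorem** [8], in a slightly weakened form. Let $(\mathcal P_i)_{i\in I}$ be finitely many finite families of nonempty sets of size at most $r$. Suppose that, for every nonempty $I'\subseteq I$, no set of at most $2r|I'|$ points meets all members of $\bigcup_{i\in I'}\mathcal P_i$. Then there are pairwise disjoint sets $P_i\in\mathcal P_i$, $i\in I$.

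A random edge set $E$ is *$q$-spread* if $\mathbb P(S\subseteq E)\le q^{|S|}$ for every edge set $S$.

**The spread theorem** (Frankston, Kahn, Narayanan and Park [6]). There is an absolute constant $C$ with the following property. If $E$ is $q$-spread and always has size at most $\ell$, where $\ell\ge2$, and $p\ge Cq\log\ell$, then with probability at least $1/2$ the graph $G(n,p)$ contains a set in the support of $E$.

### Two standard consequences

**Lemma 4.** *Let $H\subseteq F$ have an edge, let $z\in V(H)$, and let $\gamma>0$. There is $c>0$ such that the following holds for large $n$. If $S\ne\emptyset$ and $U$ are disjoint and $|U|\ge\gamma n$, then with probability at least $1-\exp(-c\Lambda)$ some embedding of $H$ in $G(n,p)$ maps $z$ into $S$ and all other vertices into $U$. Here $\Lambda$ is the minimum, over $J\subseteq H$ with $e(J)\ge1$, of*
$$\Lambda_J=\begin{cases}|S|\,n^{f(J)-1}\lambda^{e(J)}&\text{if }z\in V(J),\\ n^{f(J)}\lambda^{e(J)}&\text{otherwise.}\end{cases}$$

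*Proof.* The expected number of such embeddings is $\mu=\Theta(|S|n^{v(H)-1}p^{e(H)})$. Fix a potential embedding $\phi$, and consider those $\psi$ with $\psi(H)\cap\phi(H)=\psi(J)$. There are $O(n^{v(H)-v(J)})$ of them if $z\in V(J)$, and $O(|S|n^{v(H)-v(J)-1})$ otherwise. Given that $\phi$ is present, each is present with probability $p^{e(H)-e(J)}$. Their conditional expected number is thus $O(\mu/\Lambda_J)$. So $\mu+\Delta=O(\mu^2/\Lambda)$, and Janson's inequality applies. ∎

In particular, if $|S|,|U|=\Omega(n)$ and $\lambda=\Omega(1)$, the failure probability is
$$\exp(-\Omega(\lambda n)).\tag{4}$$

The edges between clusters can be supplied at a much lower density. Contracting dense subgraphs in this way is also the approach of [7].

**Lemma 5.** *There is $\rho\in(0,1/4)$ such that the union of any given $\widehat F$-factor on $[n]$ with $G(n,n^{-1/m-\rho})$ whp contains an $F$-factor.*

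*Proof.* Assume $F\ne\widehat F$. Every edge of $F$ outside $\widehat F$ meets at least two clusters. If $a\ge2$ clusters together span $b$ such edges, then $a-b/m>1$ by the maximality of clusters. Hence there is $m'\in(0,m)$ such that always $b\le m'(a-1)$.

The given factor supplies $N=n/r$ embeddings of each cluster. Independently for each cluster, assign these embeddings to $N$ groups by a uniformly random bijection. Let $E$ be the set of additional edges needed to turn every group into a copy of $F$.

Suppose $\mathbb P(S\subseteq E)>0$. The edges of $S$ join the tiles they meet into connected classes, of sizes $a_1,\dots,a_j\ge2$, and $|S|\le m'\sum(a_i-1)$. If $S\subseteq E$, each class lies in a single group. Since $N(N-1)\cdots(N-a+1)\ge(N/\mathrm e)^a$ for $a\le N$,
$$\mathbb P(S\subseteq E)\le N^j(\mathrm e/N)^{\sum a_i}\le(\mathrm e^2/N)^{\sum(a_i-1)}\le(\mathrm e^2/N)^{|S|/m'}.$$
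Take $\rho<\min\{1/4,\,1/m'-1/m\}$. Then $G(n,n^{-1/m-\rho})$ can be coupled to contain $\lceil\log n\rceil$ independent random graphs, each dense enough for the spread theorem. ∎

## 3. Absorbers

In this section $n$ need not be divisible by $r$. We first show that an absorber is forced by $O(n)$ successive requests, each asking for a copy of $F$ on some member of a dense family of $r$-sets. We then show that the random graph can meet all the requests.

### A bipartite template

**Lemma 6.** *Let $\Gamma$ be an ordinary bipartite graph with sides $P,Q$, each of size at least $11t$. Suppose there is an edge between every $t$-subset of $P$ and every $t$-subset of $Q$. Then there are $P_0\subseteq P$ and disjoint $Q_0,W\subseteq Q$, with $|W|=2t$, such that $\Gamma[P_0,Q_0\cup W']$ has a perfect matching for every $t$-subset $W'\subseteq W$.*

*Proof.* Let $R$ consist of $7t$ vertices from each side. Let $B$ be a largest vertex set with
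$$|B|\le3t\quad\text{and}\quad|(N(B)\cap R)\setminus B|\le|B|.$$
If $|B|\ge2t$, then $B$ has $t$ vertices on one side, so $|N(B)\cap R|>6t$, a contradiction. Thus $|B|<2t$. By maximality, every set $S$ of at most $t$ vertices outside $B$ has at least $|S|$ neighbours in $R\setminus B$.

Choose $P_0,Q_0,W$ outside $B$, of sizes $8t,7t,2t$, with $R\setminus B\subseteq P_0\cup Q_0$. Suppose $\Gamma[P_0,Q_0\cup W']$ has no perfect matching. By Hall's theorem it has sets $S,S'$ on opposite sides, with no edge between them and $|S|+|S'|>8t$. One of them, say $S$, has fewer than $t$ vertices. It has at least $|S|$ neighbours in this subgraph, all outside $S'$. So $|S|+|S'|\le8t$, a contradiction. ∎

### Forcing an absorber

A *$\beta$-strategy* assigns to each finite sequence of $r$-subsets of $[n]$ a family of at least $\beta\binom nr$ such subsets. A sequence is *legal* if each term belongs to the family assigned to the sequence of preceding terms. For a family $\mathcal H$ of $r$-sets, a set is *$\mathcal H$-matchable* if it is a disjoint union of members of $\mathcal H$. The empty set is matchable.

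**Proposition 7.** *For each $r\ge2$ there are $\beta\in(0,1)$ and $L\in\mathbb N$ such that, for large $n$ and $t=\lfloor n/(24r)\rfloor$, some $\beta$-strategy has the following property. If $\mathcal H$ is the set of terms of any legal sequence of length $Ln$, then there are disjoint $A,W\subseteq[n]$, with $|W|=2t$, such that $A\cup W'$ is $\mathcal H$-matchable for every $t$-subset $W'\subseteq W$.*

*Proof.* We maintain two families of $r$-sets, both initially empty: the *real* sets $\mathcal H$ and the *virtual* sets $\mathcal V$. A *matching* is a possibly empty family of disjoint sets.

Let $\mathcal C=\mathcal C(\mathcal H,\mathcal V)$ consist of all $A\subseteq[n]$ with this property: for every matching $M\subseteq\mathcal V$ whose members avoid $A$, the set $A\cup\bigcup M$ is $\mathcal H$-matchable. Initially $\mathcal C=\{\emptyset\}$. For an $r$-set $Z$ put
$$\partial Z=\{A\in\mathcal C: A\cap Z=\emptyset,\ A\cup Z\notin\mathcal C\}.$$
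This family controls both the gain from making $Z$ real and the loss from making it virtual.

**(R)** *If $Z$ is added to $\mathcal H$, then $\mathcal C$ keeps all its members and gains $A\cup Z$ for every $A\in\partial Z$.*

Indeed, if $M$ avoids $A\cup Z$, then $A\cup\bigcup M$ is matchable and disjoint from $Z$.

**(V)** *If pairwise intersecting sets $Z_1,\dots,Z_d$ are added to $\mathcal V$, then $\mathcal C$ keeps every member outside $\bigcup_i\partial Z_i$.*

Indeed, let $A$ be such a member. A new matching $M$ avoiding $A$ contains exactly one of the added sets, say $Z_i$. As $A\notin\partial Z_i$, the set $A\cup Z_i$ belongs to the old $\mathcal C$. Apply its defining property to $M\setminus\{Z_i\}$.

Put $\alpha=4^{-25r}$, and for a family $\mathcal A$ let $w(\mathcal A)=\sum_{A\in\mathcal A}\alpha^{|A|}$. Fix $d$ with $2^{25}(11/12)^d\le1/4$. Call $Z$ *heavy* if $w(\partial Z)\ge w(\mathcal C)/(2d)$.

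Fix $Q\subseteq[n]$ of size $12t$. We will choose $12t$ disjoint $(r-1)$-subsets of $[n]\setminus Q$, called *sockets*. A socket $S$ is *adjacent* to $y\in Q$ if $S\cup\{y\}\in\mathcal V$. Let
$$\Xi=\sum_{Q'\subseteq Q,\ |Q'|=t}2^{25j(Q')},$$
where $j(Q')$ counts the sockets chosen so far that have no neighbour in $Q'$. Choose $c_r\in(0,1)$ with $12t\binom{\lceil n/2\rceil}{r-1}\ge c_r\binom nr$ for large $n$, and put $\beta=c_r/(4d)$.

Until there are $12t$ sockets, repeat the following.

*Real step.* If at least $\beta\binom nr$ sets are heavy, request a heavy set as the next term of the sequence, and add it to $\mathcal H$. By (R), $w(\mathcal C)$ grows by a factor of at least $1+\alpha^r/(2d)$.

*Virtual step.* Otherwise, choose a new socket $S$ and $y_1,\dots,y_d\in Q$, and add the sets $S\cup\{y_i\}$ to $\mathcal V$. Make the choice, by a fixed rule, so that none of these sets is heavy and $\Xi$ at most doubles. By (V), at least half of $w(\mathcal C)$ remains.

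To see that such a choice exists, note that at least $n-12rt\ge n/2$ vertices lie outside $Q$ and the earlier sockets. Choose $S$ uniformly among their $(r-1)$-subsets, and the $y_i$ independently and uniformly from $Q$. Some $S\cup\{y_i\}$ is heavy with probability at most $d\beta/c_r=1/4$. The expected increase in $\Xi$ is at most $2^{25}(11/12)^d\,\Xi\le\Xi/4$, so $\Xi$ more than doubles with probability at most $1/4$.

There are at most $12t\le n$ virtual steps. After $i$ real steps we therefore have
$$2^{-n}\left(1+\frac{\alpha^r}{2d}\right)^i\le w(\mathcal C)\le2^n.$$
So the procedure ends after at most $Ln$ real steps, for some $L=L(r)$. It defines a $\beta$-strategy if we allow all $r$-sets once it has ended, and after any illegal sequence.

At the end $w(\mathcal C)\ge2^{-n}$, so some $A_0\in\mathcal C$ has $\alpha^{|A_0|}\ge4^{-n}$. Thus $|A_0|\le n/(25r)\le t$. Also $\Xi\le2^{12t}\cdot2^{12t}<2^{25t}$, so $j(Q')<t$ for every $Q'$.

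Delete the sockets meeting $A_0$ and the vertices of $Q\cap A_0$. The remaining bipartite adjacency graph satisfies the hypothesis of Lemma 6, which gives $P_0,Q_0,W$. For each $t$-subset $W'\subseteq W$, its perfect matching gives a matching $M\subseteq\mathcal V$ that avoids $A_0$ and has union $\bigcup P_0\cup Q_0\cup W'$. Since $A_0\in\mathcal C$, the sets $A=A_0\cup\bigcup P_0\cup Q_0$ and $W$ are as required. ∎

### Following a strategy in the random graph

The next lemma is one round of the argument of Park and Pham [17].

**Lemma 8.** *Let $E$ be $q$-spread and always of size at most $\ell$. Let $0<q\le p<1$ and $h\ge0$. The probability that every set in the support of $E$ has more than $h$ edges missing from $G(n,p)$ is at most $2^\ell(q/p)^h$.*

*Proof.* Call such an outcome $G$ *failing*. Let $\mathcal M(G)$ consist of the inclusion-minimal sets of the form $E'\setminus G$, with $E'$ in the support. Every set in the support contains one of these, so $\sum_{T\in\mathcal M(G)}q^{|T|}\ge1$. Write $\pi$ for the law of $G(n,p)$. Then
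$$\sum_{G\text{ failing}}\pi(G)\le\sum_{G\text{ failing}}\ \sum_{T\in\mathcal M(G)}\pi(G)q^{|T|}\le(q/p)^h\sum_{G}\sum_{T\in\mathcal M(G)}\pi(G\cup T).$$
Given a graph $G'$ occurring as $G\cup T$, fix a set $E'\subseteq G'$ in the support. For any pair $(G,T)$ giving $G'$ we have $E'\setminus G\subseteq T$, so minimality gives $T\subseteq E'$. Since $G=G'\setminus T$, there are at most $2^\ell$ such pairs. ∎

**Proposition 9.** *Given $F$, $\beta\in(0,1)$, $L\in\mathbb N$ and $M>0$, there is $C$ such that the following holds for large $n$, all $p\ge Cn^{-1/m}$ and any given $\beta$-strategy. With probability at least $1-\mathrm e^{-Mn}$, there is a legal sequence of length $Ln$ in which every term spans a copy of $F$ in $G(n,p)$.*

*Proof.* We may assume $p<1$. Let $b=\lfloor\beta n/(2r^2)\rfloor$. A *block* is a list of $b$ disjoint copies of $F$, placed in $[n]$ by a uniformly random injection.

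The edge set of a block is $q$-spread for $q=(\mathrm e^2r/n)^{1/m}$. Indeed, suppose an edge set $S$ can occur in a block, and its components have $a_1,\dots,a_j\ge2$ vertices. Then $|S|\le m\sum(a_i-1)$. The vertices of the $i$th component have at most $nr^{a_i-1}$ possible preimages under the injection. So $S$ occurs with probability at most
$$\prod_i nr^{a_i-1}(\mathrm e/n)^{a_i}\le(\mathrm e^2r/n)^{\sum(a_i-1)}\le q^{|S|}.$$

Concatenate $D$ independent blocks into a list of $N=Db$ copies, where the constant $D$ is chosen so that $\beta N/8\ge Ln$. The edge set of the list is $Dq$-spread, by summing over the assignments of the edges of $S$ to blocks.

Choose $\delta\in(0,1/2)$ with $\delta\log(\mathrm e/\delta)\le\beta/64$. Call the list *robust* if, after any deletion of at most $\delta N$ entries, the remaining vertex sets contain a legal subsequence of length $Ln$.

Fix the deleted positions. Scan the remaining entries in order, keeping an entry whenever it legally extends the sequence kept so far. Given all earlier entries, the next vertex set is uniform among the $r$-sets avoiding a set of at most $rb$ vertices. This restriction excludes at most a fraction $r^2b/n\le\beta/2$ of all $r$-sets. Hence each scanned entry is kept with conditional probability at least $\beta/2$. By Chernoff's inequality, fewer than $\beta N/8$ are kept with probability at most $\mathrm e^{-\beta N/32}$.

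There are at most $(\mathrm e/\delta)^{\delta N}\le\mathrm e^{\beta N/64}$ choices of deleted positions. So the list is robust with probability at least $1/2$. Conditioned on robustness, its edge set is $2Dq$-spread.

By Lemma 8, some robust list has at most $\delta b$ edges missing from $G(n,p)$, except with probability at most
$$2^{e(F)Db}(2Dq/p)^{\delta b}.$$
This is at most $\mathrm e^{-Mn}$ for large $C$. Each edge belongs to at most $D$ copies in the list, so all but at most $\delta N$ copies are present. Robustness gives the required sequence. ∎

*Proof of Theorem 3.* Fix $U$. Apply Propositions 7 and 9 on the vertex set $U$, with $M=1/\varepsilon$, noting that $p\ge C\varepsilon^{1/m}|U|^{-1/m}$. For large $C$, the absorber exists except with probability at most $\mathrm e^{-n}$. Take a union bound over the at most $2^n$ sets $U$. ∎

## 4. Local estimates

In Sections 4 and 5, $F$ is vertex-balanced and $p^*$ is as in Theorem 1. In this section $G=G(n,p)$ with $p=ap^*$ for a constant $a>0$. Thus
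$$\kappa\lambda^s=a^s\log n,\qquad\lambda\to\infty,\qquad\lambda=n^{o(1)}.$$

The *petal* of a graph rooted at $x$ is its vertex set with $x$ removed. A *petal of $x$* means the petal of a tile containing $x$, rooted there.

A set $\mathcal B$ of types is *blocking* if it meets every $\mathcal T_z$. Types with fewer than $s$ edges contribute $o(\lambda^s)$ to the sum below, and types with more contribute $\omega(\lambda^s)$. Hence
$$\min_{\mathcal B\text{ blocking}}\ \sum_{T\in\mathcal B}\frac{\lambda^{e(T)}}{\operatorname{aut}_\bullet(T)}=(\kappa+o(1))\lambda^s=(a^s+o(1))\log n.\tag{5}$$

**Lemma 10.** *Let $|S|\in\{1,2\}$, let $U\subseteq[n]\setminus S$, and let $\mathcal B_x$ be a set of types for each $x\in S$. The probability that no $x\in S$ is the root of a copy of a type in $\mathcal B_x$ with petal in $U$ is at most*
$$\exp\left(-\sum_{x\in S}\sum_{T\in\mathcal B_x}\left(\frac{|U|}n\right)^{v(T)-1}\frac{\lambda^{e(T)}}{\operatorname{aut}_\bullet(T)}+o(1)\right).$$

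*Proof.* The double sum is the expected number of these copies, up to $o(1)$. It suffices to show $\Delta=o(1)$.

Suppose two distinct copies have the same root and share an edge. Their intersection contains the root and an edge, and is a proper subgraph of one of them. By the minimality of atoms it is not tight. By (2), their union has $f\le1-\sigma$. By (1), these pairs contribute at most $n^{-\sigma+o(1)}$.

If two copies have different roots and share an edge, their union has $f\le1$ and contains two given vertices. These pairs contribute at most $n^{-1+o(1)}$. ∎

**Lemma 11.** *If $a<1$, then whp some vertex lies in no tile.*

*Proof.* Let $\mathcal B$ attain the minimum $\mu$ in (5). Let $X$ count the vertices that are not the root of a copy of any type in $\mathcal B$. Such a vertex lies in no tile. Harris's inequality gives $\mathbb EX\ge n\mathrm e^{-\mu-o(1)}\to\infty$. Lemma 10 with $|S|=2$ and $U=[n]\setminus S$ gives $\mathbb E[X(X-1)]\le n^2\mathrm e^{-2\mu+o(1)}$. Chebyshev's inequality finishes the proof. ∎

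**Lemma 12.** *Fix $\varepsilon\in(0,1/10)$, an integer $K\ge1$, and $b<a^s(1-3\varepsilon)^r$. Let $V_0$ be a given set of $\lfloor\varepsilon n\rfloor$ vertices. Call a vertex* bad *if it does not have $K$ pairwise disjoint petals avoiding $V_0$. If $|S|\in\{1,2\}$, then*
$$\mathbb P(\text{all vertices of }S\text{ are bad})=O(n^{-b|S|}).$$

*Proof.* Partition $[n]\setminus V_0$ into $V_1,V_2$, with $|V_1|=\lfloor\varepsilon n\rfloor$. Let $\theta>0$ be a small constant. Call $x$ *rich* if there is $z\in V(F)$ such that every $T\in\mathcal T_z$ has at least $\theta\log n$ copies rooted at $x$ with pairwise disjoint petals in $V_2$.

*Step 1: the probability that no vertex of $S$ is rich.* Suppose this happens. For each $x\in S$, the types with too few such copies form a blocking set $\mathcal B_x$. Take a maximal family of disjoint petals for each $x\in S$ and $T\in\mathcal B_x$, and let $Y$ be the union of all these petals. Then $|Y|\le C_F\theta\log n$, with $C_F$ depending only on $F$. Moreover, $Y$ meets every petal in $V_2$ of a copy of a type in $\mathcal B_x$ rooted at $x$.

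Let $Z$ be an independent uniformly random $\lfloor\varepsilon n\rfloor$-subset of $[n]$. It contains $Y$ with conditional probability at least $(\varepsilon/2)^{|Y|}$. When it does, none of these copies has its petal in $U=V_2\setminus(S\cup Z)$.

Now $|U|\ge(1-3\varepsilon)n-2$. Condition on $Z$, apply Lemma 10 and (5), and sum over the boundedly many choices of blocking sets. We obtain
$$\mathbb P(\text{no vertex of }S\text{ is rich})\le n^{C_F\theta\log(2/\varepsilon)}\,n^{-|S|a^s(1-3\varepsilon)^r+o(1)}.$$
This is $O(n^{-b|S|})$ if $\theta$ is small enough.

*Step 2: a given vertex $x$ is both rich and bad with probability $n^{-\omega(1)}$.* Expose the edges inside $V_2\cup\{x\}$, and suppose $x$ is rich, as witnessed by $z$. Let $D$ be the union of the atoms at $z$, and $C$ the cluster of $z$. The atoms share only $z$. So a greedy choice gives $\lfloor\theta\log n/r\rfloor$ embeddings of $D$ with $z\mapsto x$ and with pairwise disjoint petals in $V_2$. Call these *bases*.

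If $D=C$, then $x$ is not bad. Otherwise put $g=e(C)-e(D)\ge1$. Take $K$ disjoint groups of $N=\Theta(\log n)$ bases, and $K$ disjoint subsets of $V_1\setminus\{x\}$ of size $\Theta(n)$, one for each group. It suffices to extend one base from each group to an embedding of $C$ with the new vertices in that group's subset. As $D$ is induced, the $g$ required edges are unexposed.

Fix a group. The expected number of extensions is
$$\mu=\Theta(Nn^{v(C)-v(D)}p^g)=\Theta(N\lambda^g).$$
Condition on one extension $\phi$ being present. Consider the extensions $\psi$ sharing an unexposed edge with it, and define $J\subseteq C$ by $\psi(J)=\psi(C)\cap\phi(C)$.

* If the bases agree, then $J$ contains $D$ and at least one more edge. The expected number of these $\psi$ is $O(n^{1-f(J)}\lambda^{e(C)-e(J)})=O(\lambda^{g-1})$.
* If the bases differ, then $V(J)\cap V(D)=\{z\}$. So $J$ contains $z$ and an edge but no atom at $z$, and is therefore not tight. The expected number of these $\psi$ is
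$$O\big(Nn^{v(C)-v(D)-v(J)+1}p^{g-e(J)}\big)=O\big(N\lambda^gn^{1-f(J)}\big)=o(1).$$

Thus $\mu+\Delta=O(\mu\lambda^{g-1})$. By Janson's inequality, the group has no extension with probability at most $\exp(-\Omega(N\lambda))=n^{-\omega(1)}$. Steps 1 and 2 together prove the lemma. ∎

**Lemma 13.** *There are $\zeta\in(0,1/2)$ and $K_0\in\mathbb N$, depending only on $F$, with the following property. Let $1/2\le a\le1$, and let $V_0$ be a given set of at most $n/10$ vertices. Whp, for all $S,Y\subseteq[n]$ with $1\le|S|\le n/(20r)$ and $|Y|\le5r|S|$:*

*(a) if $|S|\ge n^{1-\zeta}$, some vertex of $S$ has a petal disjoint from $V_0\cup Y$;*

*(b) if $|S|<n^{1-\zeta}$, some vertex of $S$ does not have $K_0$ pairwise disjoint petals all meeting $Y$.*

*Proof.* Write $u=|S|$.

(a) Choose $z$ with $s_z=s$. Apply Lemma 4 to the cluster of $z$, with $U=[n]\setminus(V_0\cup S\cup Y)$, which has size at least $n/2$. A tight subgraph containing $z$ and an edge has at least $s$ edges, so $\Lambda\ge\min\{u\lambda^s,n\lambda\}$. The failure probability is therefore at most $\exp(-c\min\{u\log n,n\lambda\})$, where $c=c(F)>0$.

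For a given $u\ge n^{1-\zeta}$, the number of pairs $(S,Y)$ is at most
$$\min\{\exp(6ru(1+\zeta\log n)),\,4^n\}.$$
The union bound succeeds for $\zeta=\min\{c/(12r),1/4\}$.

(b) We first show that whp the following degree bound holds: for each nonempty $J\subseteq F$, each vertex lies in at most $n^{f(J)-1+\zeta/4}$ copies of $J$. By (3), a union of $j$ copies of $J$ through one vertex has $f\le1+j(f(J)-1)$. By (1), the $j$th moment of the number of copies through that vertex is at most $n^{j(f(J)-1)+o(1)}$. Markov's inequality with a fixed $j>8/\zeta$ and a union bound give the degree bound.

Put $K_1=\lceil14r/\zeta\rceil$ and $K_0=2^rK_1$. Suppose (b) fails for $S,Y$, and fix $K_0$ witnessing petals for each $x\in S$. Let $S'$ be a uniformly random subset of $S$. A witnessing pair $(x,P)$ satisfies $x\in S'$ and $P\cap S'=\emptyset$ with probability at least $2^{-r}$. So some $S'$ has at least $K_1u$ such pairs. The corresponding tiles have pairwise disjoint sets of edges at their roots.

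Now fix $u$ and sets $S',Y$ with $|S'|\le u$ and $|Y|\le5ru$. Expose $G-S'$, and assume that it satisfies the degree bound. A *candidate* consists of a vertex $x\in S'$, a cluster $C$, a vertex $z\in V(C)$, and an embedding of $C-z$ in $G-S'$ that meets $Y$. It is *completed* if the edges needed to extend the embedding by $z\mapsto x$ are present.

Since $f(C-z)=\deg_C(z)/m$, a candidate is completed with probability $n^{-f(C-z)+o(1)}$. The expected number of completed candidates is thus at most
$$u^2n^{-1+\zeta/4+o(1)}\le un^{-\zeta/2}.$$
The probability of completing $K_1u$ candidates with pairwise disjoint sets of required edges is at most
$$\frac{(un^{-\zeta/2})^{K_1u}}{(K_1u)!}\le n^{-\zeta K_1u/2}\le n^{-7ru}.$$
There are at most $(n+1)^{6ru}$ choices of $(S',Y)$. Summing over $u\ge1$ proves (b). ∎

## 5. Proof of Theorem 1

We need a variant of Haxell's theorem in which petals may meet the set being covered.

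**Lemma 14.** *Let $L\subseteq[n]$. For $x\in L$, let $\mathcal P_x$ be a family of nonempty subsets of $[n]\setminus\{x\}$ of size at most $r$. Suppose that, for every nonempty $S\subseteq L$, no set of at most $4r|S|$ vertices meets all members of $\bigcup_{x\in S}\mathcal P_x$. Then $L$ can be covered by pairwise disjoint sets of the form $\{x\}\cup P$, with $x\in L$ and $P\in\mathcal P_x$.*

*Proof.* Apply Haxell's theorem with each family listed twice. This chooses two members of each $\mathcal P_x$, with all $2|L|$ chosen sets pairwise disjoint.

We show by induction that every $L'\subseteq L$ has a cover as required, using only vertices $x\in L'$ and their chosen sets. Let $L'\ne\emptyset$. At most $|L'|$ of its $2|L'|$ chosen sets meet $L'$. So some $x\in L'$ has a chosen set $P$ disjoint from $L'$. Cover $L'\setminus\{x\}$ by induction. If $x$ is still uncovered, add $\{x\}\cup P$, which is then disjoint from all sets already used. ∎

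### Set-up

Take $\rho$ from Lemma 5 and $\zeta,K_0$ from Lemma 13. Put $K=K_0+r$ and $b=1-\rho/2$. Fix any $\varepsilon\in(0,1/10)$ small enough that $b<(1-\varepsilon)^s(1-3\varepsilon)^r$, and put $\xi=\varepsilon/(100r^2)$.

Let $p_\pm=(1\pm\varepsilon)p^*$ and $G_\pm=G_{p_\pm}$. Let $R\sim G(n,q)$, with $q=n^{-1/m-\rho}$, be independent of the process. Let $\tau$ be the first time that every vertex lies in a tile of $G_p$. Fix $V_0$ of size $\lfloor\varepsilon n\rfloor$, and let $B$ be the set of vertices that are bad in $G_-$ in the sense of Lemma 12.

The following hold whp.

* **(P1)** $p_-<\tau\le p_+$.
* **(P2)** $|B|\le n^{1/4}$, and no connected union of at most four tiles of $G_+$ contains two vertices of $B$.
* **(P3)** No vertex of $B$ lies in a tile of $R\cup G_+$ that uses an edge of $R$.
* **(P4)** For all disjoint $S,U$ of size at least $\xi n/3$, the graph $G_-$ has a copy of $\widehat F$ with one vertex in $S$ and the others in $U$. In particular, every set of at least $\xi n$ vertices contains a copy of $\widehat F$.
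* **(P5)** $G_-$ satisfies the conclusions of Lemma 13, and of Theorem 3 for $\widehat F$ and $\varepsilon/2$.

The lower bound in (P1) is Lemma 11. For the upper bound, apply Lemma 12 with $a=1+\varepsilon$ and with its own parameter $\varepsilon$ so small that its exponent $b$ can exceed 1.

For (P2), Lemma 12 gives $\mathbb E|B|=O(n^{\rho/2})$. By (1) and (3), two given vertices lie in a connected union of at most four tiles of $G_+$ with probability at most $n^{-1+o(1)}$. This event is decreasing in the labels, whereas badness is increasing. By Harris's inequality and Lemma 12, the expected number of offending pairs is at most $n^{2-2b-1+o(1)}=o(1)$.

For (P3), the expected number of such tiles through a given vertex is
$$O\Big(\sum_Cn^{v(C)-1}q(p_++q)^{e(C)-1}\Big)=n^{-\rho+o(1)},$$
where the sum is over clusters. By Harris's inequality, the expected number of offending vertices is at most $n^{1-b-\rho+o(1)}=o(1)$.

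Property (P4) follows from (4) and a union bound. For (P5), note that $\widehat F$ has the same $r$ and $m$ as $F$.

### Building an $\widehat F$-factor of $G_\tau$

Assume (P1)–(P5). The construction is deterministic.

**Step 1: cover the bad vertices.** For each vertex of $B$, choose a tile of $G_\tau$ containing it. By (P2) these tiles are disjoint. Let $X$ be the set of their vertices, so $B\subseteq X$ and $|X|\le rn^{1/4}$. From now on all tiles and petals are taken in $G_-\subseteq G_\tau$. We claim:

> $(*)$ If $S\subseteq[n]\setminus X$, $1\le|S|\le\xi n$ and $|Y|\le4r|S|$, then some vertex of $S$ has a petal disjoint from $V_0\cup X\cup Y$.

If $|S|\ge n^{1-\zeta}$, apply Lemma 13(a) to $X\cup Y$. Otherwise, note that each $x\in S$ has $K$ disjoint petals avoiding $V_0$. By (P2), together these petals meet at most one of the tiles chosen for $B$. So at most $r$ of them meet $X$, and at least $K_0$ avoid $V_0\cup X$. Now Lemma 13(b) gives $(*)$.

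**Step 2: reserve an absorber.** By (P5), the set $V_0\setminus X$ contains an $\widehat F$-absorber $(A,W)$ of capacity
$$t\ge\varepsilon n/(25r)=4r\xi n.$$
Put $V'=[n]\setminus(X\cup A\cup W)$.

**Step 3: cover the vertices poorly connected to $W$.** Call $S\subseteq V'$ *obstructed* if some set of at most $2r|S|$ vertices meets every petal of a vertex of $S$ that lies in $W$. The empty set is obstructed, and a disjoint union of obstructed sets is obstructed.

Let $L$ be a largest obstructed set of size at most $2\xi n$, with witness $Y$. Since $|W\setminus Y|\ge2t-4r\xi n\ge\xi n$, property (P4) forces $|L|<\xi n$. By maximality, no nonempty subset of $V'\setminus L$ of size at most $\xi n$ is obstructed.

By $(*)$, Lemma 14 applies to $L$ and the petals avoiding $V_0\cup X$. It covers $L$ by at most $\xi n$ disjoint tiles, all inside $V'$.

**Step 4: cover the rest of $V'$.** By (P4), remove disjoint copies of $\widehat F$ from the uncovered part of $V'$ until fewer than $\xi n$ vertices remain. No nonempty set of remaining vertices is obstructed. By Haxell's theorem, the remaining vertices have pairwise disjoint petals in $W$. Add the corresponding tiles.

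**Step 5: complete the single tiles.** Steps 1, 3 and 4 used at most $3\xi n$ single tiles. Complete each in turn to a copy of $\widehat F$: find a copy of $\widehat F$ in the unused part of $W$, and take from it the missing clusters. The completed copies have at most $3r\xi n<t$ vertices in total. So at least $t$ vertices of $W$ remain unused throughout, and (P4) applies each time.

**Step 6: absorb.** The covered vertices are now partitioned into copies of $\widehat F$. The uncovered set is $A\cup W''$, where $W''\subseteq W$ and $|W''|\ge t$. Both $|A|+|W''|$ and $|A|+t$ are divisible by $r$. By (P4), remove copies of $\widehat F$ from $W''$ until exactly $t$ vertices remain. The absorber covers these together with $A$.

Thus whp $G_\tau$ has an $\widehat F$-factor.

### Conclusion

Since $R$ is independent of the process, Lemma 5 shows that whp $R\cup G_\tau$ has an $F$-factor.

By the definition of $\tau$, some vertex $x$ lies in no tile of $G_p$ for any $p<\tau$. By (P1), $x\in B$. By (P3), for every $p<\tau$ the vertex $x$ lies in no tile of $R\cup G_p$, and hence in no copy of $F$. So whp both hitting times of the process $(R\cup G_p)_{p\in[0,1]}$ equal $\tau$, and $\tau>0$.

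This process has the same law as $(G_{q+(1-q)p})_{p\in[0,1]}$. Hence whp $\tau_{\rm fac}=\tau_{\rm cov}$, and their common value lies in $[p_-,p_++q]$. Since $q=o(p^*)$ and $\varepsilon$ can be arbitrarily small, $p^*$ is a sharp threshold. ∎

## 6. Proof of Theorem 2

Let $F^\circ$ be the union of the clusters that have an edge. As $F$ is not vertex-balanced, $v(F^\circ)\le r-1$. Let $\nu(G)$ be the maximum number of disjoint copies of $F^\circ$ in $G$. Then $G$ has an $\widehat F$-factor if and only if $\nu(G)\ge n/r$. Define $p^*$ by
$$\mathbb P\big(\nu(G(n,p^*))\ge n/r\big)=1/2.$$
Any collection of at most $n/r$ copies of $F^\circ$ leaves at least $n/r$ vertices uncovered.

**Order.** A cluster $C$ with an edge has $O(n\lambda^{e(C)})$ copies in expectation. Markov's inequality gives $p^*=\Omega(n^{-1/m})$. If $\lambda$ is a large constant, then by (4) whp every set of $n/r$ vertices contains $F^\circ$, and a greedy choice gives $\nu\ge n/r$. So $p^*=\Theta(n^{-1/m})$.

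**Sharpness.** Changing the edges at one vertex changes $\nu$ by at most one. By vertex exposure and the bounded differences inequality, whp $\nu$ is within $n^{2/3}$ of its mean. By the choice of $p^*$, whp
$$|\nu(G(n,p^*))-n/r|\le2n^{2/3}.\tag{6}$$

Fix $\varepsilon\in(0,1)$. In $G(n,\varepsilon p^*)$, a given set of $n/r$ vertices whp contains at least $n^{3/4}$ disjoint copies of $F^\circ$. This follows from (4) and a union bound over the $\mathrm e^{o(n)}$ ways of deleting at most $rn^{3/4}$ vertices. Consequently, for any given graph $G$, whp
$$\nu\big(G\cup G(n,\varepsilon p^*)\big)\ge\min\{\nu(G),n/r\}+n^{3/4}.\tag{7}$$

Apply (7) to an independent $G\sim G(n,(1-\varepsilon)p^*)$. The union has edge probability at most $p^*$, so (6) forces $\nu(G)<n/r$ whp. Thus whp there is no $F$-factor at density $(1-\varepsilon)p^*$.

Applying (7) instead to $G\sim G(n,p^*)$, and using (6), shows that whp there is an $\widehat F$-factor at density $(1+\varepsilon)p^*$. By Lemma 5, whp there is an $F$-factor at density $(1+2\varepsilon)p^*$. Hence $p^*$ is a sharp threshold.

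**The cover time.** Let $z$ be a vertex of $F$ that forms a cluster by itself. No subgraph containing $z$ and an edge is tight. Put $c=\sigma/(2e(F))$ and $\lambda=n^{-c}$. Apply Lemma 4 with $H=F$, $S=\{x\}$ and $U=[n]\setminus\{x\}$. Then $\Lambda\ge n^{\sigma/2}$. A union bound over $x$ shows that whp $\tau_{\rm cov}\le n^{-1/m-c}$. ∎

## References

1. B. Bollobás and A. Thomason, Random graphs of small order, in *Random Graphs '83*, North-Holland, 1985, 47–97.
2. J. Böttcher, Large-scale structures in random graphs, arXiv:1702.02648.
3. F. Burghart, A. Heckel, M. Kaufmann, N. Müller and M. Pasch, Sharp thresholds for factors in random graphs, arXiv:2411.14138.
4. F. Burghart, M. Kaufmann, N. Müller and M. Pasch, The hitting time of nice factors, arXiv:2409.17764.
5. P. Erdős and A. Rényi, Probabilistic methods in group theory, *J. Analyse Math.* 14 (1965), 127–138.
6. K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds versus fractional expectation-thresholds, *Ann. of Math.* 194 (2021), 475–495.
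7. S. Gerke and A. McDowell, Nonvertex-balanced factors in random graphs, *J. Graph Theory* 78 (2015), 269–286.
8. P. E. Haxell, A condition for matchability in hypergraphs, *Graphs Combin.* 11 (1995), 245–248.
9. A. Heckel, Random triangles in random graphs, *Random Structures Algorithms* 59 (2021), 616–621.
10. A. Heckel, M. Kaufmann, N. Müller and M. Pasch, The hitting time of clique factors, *Random Structures Algorithms* 65 (2024), 275–312.
11. S. Janson, T. Łuczak and A. Ruciński, *Random Graphs*, Wiley, 2000.
12. A. Johansson, J. Kahn and V. Vu, Factors in random graphs, *Random Structures Algorithms* 33 (2008), 1–28.
13. J. Kahn, Hitting times for Shamir's problem, *Trans. Amer. Math. Soc.* 375 (2022), 627–668.
14. J. Kahn, Asymptotics for Shamir's problem, *Adv. Math.* 422 (2023), 109019.
15. T. Łuczak and A. Ruciński, Tree-matchings in graph processes, *SIAM J. Discrete Math.* 4 (1991), 107–120.
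16. R. Montgomery, Spanning trees in random graphs, *Adv. Math.* 356 (2019), 106793.
17. J. Park and H. T. Pham, A proof of the Kahn–Kalai conjecture, *J. Amer. Math. Soc.* 37 (2024), 235–243.
18. O. Riordan, Random cliques in random graphs and sharp thresholds for $F$-factors, *Random Structures Algorithms* 61 (2022), 619–637.
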